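# A dimension-free circle method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hardy–Littlewood asymptotic formula for a system of forms of degree $k$ whenever a geometric ratio $\kappa$ exceeds a constant depending only on $k$. Every complete intersection, however singular, has $\kappa\ge1$. We deduce asymptotic formulas for Waring's problem, and for general noncommutative forms, in every order of every semisimple $\mathbb Q$-algebra, with a number of variables independent of the algebra. For sums of squares in a simple algebra we find the exact threshold: seven variables for quaternion algebras and five for all others.

## 1. Introduction

Let $F=(F_1,\dots,F_R)$ be integral forms of degree $k\ge2$ in $n$ variables. A *box* is a product of compact intervals, possibly points, in the coordinates of some basis of $\mathbb Z^n$. For a box $\mathcal B$ and $P\ge2$, with $e(t)=\exp(2\pi it)$, put
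$$S(\alpha)=P^{-n}\sum_{x\in P\mathcal B\cap\mathbb Z^n}e(\alpha\cdot F(x)),\qquad S_{q,a}=q^{-n}\sum_{x\bmod q}e\Big(\frac{a\cdot F(x)}q\Big),\qquad I(\gamma)=\int_{\mathcal B}e(\gamma\cdot F(x))\,dx,$$
$$\mathfrak S(\nu)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}S_{q,a}\,e(-a\cdot\nu/q),\qquad \mathfrak J(\mu)=\int_{\mathbb R^R}I(\gamma)e(-\gamma\cdot\mu)\,d\gamma .$$
Call $F$ **Hardy–Littlewood** if, for every box, $\mathfrak S$ and $\mathfrak J$ converge absolutely and there is $\delta>0$ such that, uniformly in $\nu\in\mathbb Z^R$,
$$\#\{x\in P\mathcal B\cap\mathbb Z^n:F(x)=\nu\}=\mathfrak S(\nu)\,\mathfrak J(\nu/P^k)\,P^{n-kR}+O(P^{n-kR-\delta}).$$
As usual, $\mathfrak S$ and $\mathfrak J$ are then positive when there are nonsingular solutions in every $\mathbb Z_p^n$ and in the interior of $\mathcal B$.

### Previous results

Birch [3] proved the formula when $n-\dim V^*>R(R+1)(k-1)2^{k-1}$, where $V^*$ is the locus on which the Jacobian has rank less than $R$. For $R=1$ and a smoothly weighted count, Diao and Wurzinger [6] need only $n-\dim V^*\ge2^{k+1}-3$.

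For smooth complete intersections, Rydin Myerson [12, 13, 14] obtained $n\ge9R$ for $k=2$, $n\ge25R$ for $k=3$, and $n>(k2^k+1)R$ for *generic* systems of any degree. His quadratic theorem also covers singular systems if every form in the real pencil has rank greater than $8R$. Kim and Yeon [9] recently reached $n\ge4R+1$ for smooth complete intersections of quadrics.

For equations over a number field, the number of variables can be taken independent of the field (Birch [2], Skinner [15]). To my knowledge no such result was known for noncommutative algebras. Equations over a central simple algebra of degree $d$ give very singular systems, and the general theorems above need a number of variables that grows with $d$.

Arala, Getz, Hou, Hsu, Li and Wang [1] introduced a nonabelian delta method and counted the zeros of $x_1^2\pm\dots\pm x_s^2$ for $s\ge9$, in maximal orders of rational quaternion algebras ramified at $2$ and $\infty$. They left $d\ge3$ open, tentatively suggesting that $s>4d$ might be attainable. For the matrix equation $x_1y_1+\dots+x_sy_s=0$, Browning, Kalinin, Ostafe, Schindler and Wurzinger [4] note that $s>4d$ suffices and ask whether this can be improved. Dimension-free results on the *geometry* of matrix word maps are due to Glazer and Hendel [8].

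### New results

For a form $G$ let $\operatorname{rk}G$ be the codimension of $\{\nabla G=0\}$ in $\mathbb C^n$. Put
$$Z_r=\{\beta\in\mathbb C^R:\operatorname{rk}(\beta\cdot F)\le r\}.$$
Let $\kappa=\kappa(F)$ be the largest real number such that
$$\kappa\dim Z_r\le r\qquad\text{for all integers }r\ge0 .$$
Thus the pencil may contain forms of rank far smaller than $R$, provided they are few. We have $\kappa>0$ exactly when the $F_i$ are linearly independent. Set
$$C_2=4,\qquad C_k=k(k-1)^22^k\quad(k\ge3).$$

**Theorem 1.** *If $\kappa>0$, then*
$$\int_{[0,1]^R}|S(\alpha)|^{C_k/\kappa}\,d\alpha\ll P^{-kR+\varepsilon}.\tag{1}$$
*If $\kappa>C_k$, then $F$ is Hardy–Littlewood.*

**Theorem 2.** *Suppose $V=\{F=0\}\subset\mathbb C^n$ has codimension $R$, and let $\sigma=\dim(V\cap V^*)$.*

*(a) If $s>C_k$, then $F(x_1)\pm\dots\pm F(x_s)$ is Hardy–Littlewood, whatever the singularities of $V$.*

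*(b) $F$ itself is Hardy–Littlewood if $k=2$ and $n-\sigma>4R$, or if $k\ge3$ and $n-\sigma\ge(k2^k+1)R$.*

Now let $\mathcal O$ be any order in a finite-dimensional semisimple $\mathbb Q$-algebra $A$. A homogeneous polynomial map $\mathcal O^s\to\mathcal O$ is a system with $R=\dim A$ and $n=sR$. Let $a_1,\dots,a_s\in\mathcal O\cap A^\times$.

**Theorem 3.** *(a) The map $a_1x_1^2+\dots+a_sx_s^2$ is Hardy–Littlewood for $s\ge7$. If $A\otimes\mathbb C$ has no factor $M_2(\mathbb C)$, then $s\ge5$ suffices.*

*(b) Both bounds are optimal. For suitable $a_i=\pm1$ the conclusion fails with $s=4$ in every $A$, and with $s=6$ in every quaternion algebra over a number field.*

*(c) The map $x_1y_1+\dots+x_sy_s$ is Hardy–Littlewood for $s\ge4$.*

**Theorem 4.** *Let $f\in\mathbb Z\langle X_1,\dots,X_s\rangle$ be a noncommutative form of degree $k$ whose abelianization satisfies $\operatorname{rk}f^{\rm ab}>24(k-1)^2C_k$. Then $f:\mathcal O^s\to\mathcal O$ is Hardy–Littlewood for every $A$ and $\mathcal O$. So is $a_1x_1^k+\dots+a_sx_s^k$ when $s>24(k-1)^2C_k$.*

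By Theorem 3(b) with $A=\mathbb Q$, the constant $C_2=4$ is optimal. I make no such claim for $k\ge3$, where Theorem 1 is weaker than [3, 6] if $R=1$. Our $\delta$ is small, and the error term of [1] is better where it applies. Theorem 2(b) removes the genericity assumption of [14]. Rydin Myerson is reported in [17] to have results for many equations by "$p$-adic repulsion"; I have not seen them, and they may overlap with that part.

### Method

For $k=2$ we use the height functions of Eskin, Margulis and Mozes [7], as do Kim and Yeon [9]. We work at a finite prime, where the required local estimate reduces to linear algebra.

The main new argument is for $k\ge3$. Rydin Myerson's repulsion principle compares two points at which $S$ is large. We compare $2^L$ points forming a $q$-adic binary tree, and show that the savings from the $L$ levels *multiply* (Proposition 10). The proof combines positivity of multilinear bias, as in Lovett [11], with an explicit degeneration of tensors. Polynomial interpolation was used to compare analytic ranks in [5, 10].

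## 2. Preliminaries

Implied constants may depend on $F$, $\mathcal B$ and $\varepsilon$. After changing basis and rescaling $P$, we assume that $\mathcal B\subset[-\frac12,\frac12]^n$ has sides parallel to the axes. Let $T$ be the symmetric $k$-linear map with $T(x,\dots,x)=k!\,F(x)$; it has integer coefficients. We write $\|\xi\|$ for the Euclidean distance from $\xi$ to the nearest integer vector.

### Rank

Closed cones meet at the origin, so their codimensions are subadditive under intersection. Dimension is upper semicontinuous in a closed family of cones. Hence $\operatorname{rk}$ is subadditive, is lower semicontinuous, and does not increase on restriction to a subspace. It is additive for forms in disjoint variables. Each $Z_r$ is a closed cone, and $\kappa$ is invariant under invertible complex linear changes of source and target.

**Lemma 5.** *For disjoint sets of variables $x,y$:*

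*(a) $\kappa(F(x)+G(y))\ge\kappa(F)+\kappa(G)$.*

*(b) The concatenated system $(F(x),G(y))$ has $\kappa\ge\min(\kappa(F),\kappa(G))$.*

*(c) In the setting of Theorem 2, $\kappa\ge(n-\sigma)/R\ge1$, and $\operatorname{rk}(\beta\cdot F)\ge n-\sigma-R+1$ for $\beta\ne0$.*

*Proof.* (a) Let $Z$ be a component of $Z_r$ for the sum. Let $r_1,r_2$ be the generic ranks of $\beta\cdot F$ and $\beta\cdot G$ on $Z$. Then $r_1+r_2\le r$, while $\kappa(F)\dim Z\le r_1$ and $\kappa(G)\dim Z\le r_2$.

(b) Here $Z_r=\bigcup_{r_1+r_2=r}Z_{r_1}(F)\times Z_{r_2}(G)$.

(c) Let $Z$ be a component of $Z_r$ of dimension $g\ge1$. The variety $\{(\beta,x):\beta\in Z,\ \nabla(\beta\cdot F)(x)=0\}$ has a component $W$ that dominates $Z$ and has dimension at least $g+n-r$. Choose a smooth point $(\beta,x_0)$ of $W$, above a smooth point $\beta\neq0$ of $Z$, at which $W\to Z$ is a submersion. The component $Y$ of the fibre through $x_0$ is a cone of dimension at least $n-r$, and $Y\subset V^*$.

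By Euler's identity, $\beta\cdot F(x)$ vanishes on $W$. Differentiating along $W$ and using $\nabla(\beta\cdot F)=0$ gives $\dot\beta\cdot F(x)=0$ for every $\dot\beta$ tangent to $Z$ at $\beta$ and every $x\in Y$ near $x_0$, hence for every $x\in Y$. So $Y\cap V$ is cut out in $Y$ by $R-g$ forms, and $\sigma\ge n-r-(R-g)$. Since $\sigma\le n-R$ and $g\le R$,
$$r\ge g+(n-R-\sigma)\ge g(n-\sigma)/R .$$
Both assertions follow. ∎

For a prime $q$ and $\beta\in\overline{\mathbb F}_q^{\,R}$, define $\operatorname{rk}_q\beta$ to be the rank of $\beta\cdot F$ over $\overline{\mathbb F}_q$. By semicontinuity over $\mathbb Z$, the sets $Z_r^{(q)}=\{\operatorname{rk}_q\le r\}$ and $Z_r$ are fibres of one closed subscheme of $\mathbb A^R_{\mathbb Z}$. We use the standard fact that a variety in $\mathbb A^N$ of dimension $g$, defined by equations of bounded degree, has $O(|U|^g)$ points with all coordinates in a given finite set $U$. Thus, for all large $q$,
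$$\dim Z_r^{(q)}=\dim Z_r\le r/\kappa,\qquad \#Z^{(q)}_r(\mathbb F_q)\ll q^{r/\kappa}.\tag{2}$$

### From mean values to asymptotics

Let $N(\alpha)$ count the integer vectors $x_2,\dots,x_k\in[-P,P]^n$ for which every coefficient of the linear form $\alpha\cdot T(\cdot,x_2,\dots,x_k)$ is within $1/P$ of an integer. Let $\mathfrak M(Q)$ be the set of $\alpha\equiv a/q+\gamma P^{-k}$ with $q\le Q$, $(a,q)=1$ and $|\gamma|_\infty\le Q$. We use three facts from Birch [3, §§2–5]. The first two are
$$|S(\alpha)|^{2^{k-1}}\ll P^{-(k-1)n+\varepsilon}N(\alpha),\tag{3}$$
$$S(a/q+\gamma P^{-k})=S_{q,a}I(\gamma)+O\big(q(1+|\gamma|)/P\big).\tag{4}$$
The third is that if $\dim V^*<n$ and $0<\Delta<1$, then $S(\alpha)\ll P^{-\eta}$ outside $\mathfrak M(P^\Delta)$, for some $\eta>0$.

**Lemma 6.** *Suppose that $\kappa\ge1$ and that, for some $0<\lambda<1$ and every box, $\int|S|^\lambda\ll P^{-kR+\varepsilon}$. Then $F$ is Hardy–Littlewood.*

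*Proof.* The set $V^*$ is the union of the singular loci of $\beta\cdot F$ for $\beta\ne0$. The $\beta$ of rank $r$ contribute dimension at most $(\dim Z_r-1)+(n-r)<n$.

Put $Q=P^{1/(2R+5)}$. The third fact and the hypothesis give, for some $0<\delta<1$,
$$P^{kR}\int_{\alpha\notin\mathfrak M(Q)}|S(\alpha)|\,d\alpha\ll P^{\varepsilon-(1-\lambda)\eta}\ll Q^{-\delta}.\tag{5}$$
For large $P$ the arcs in $\mathfrak M(2Q)$ are disjoint. The error in (4) contributes $O(Q^{2R+3}/P)=O(Q^{-2})$ to $P^{kR}\int_{\mathfrak M(2Q)}$. So (5) implies
$$\sum_{q,a}\int_{Q<\max(q,|\gamma|_\infty)\le2Q}|S_{q,a}I(\gamma)|\,d\gamma\ll Q^{-\delta}$$
for all large $Q$. Summing dyadically, $\sum_{q,a}\int|S_{q,a}I(\gamma)|\,d\gamma$ converges, with tail $O(Q^{-\delta})$. The term $q=1$ shows that $\mathfrak J$ converges absolutely. A box of positive volume shows that $\mathfrak S$ does. Now insert (4) and (5) into $P^n\int S(\alpha)e(-\alpha\cdot\nu)\,d\alpha$ and complete the main term. ∎

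To prove Theorem 1 it therefore suffices to prove (1).

## 3. Proof of (1) for quadratic forms

Let $T_\alpha$ be the matrix of the bilinear form $\alpha\cdot T$. For $X>0$ consider the lattice
$$\Lambda(X,\alpha)=\{(x/X,\ X(T_\alpha x-y)):x,y\in\mathbb Z^n\}\subset\mathbb R^{2n}.$$
It depends only on $\alpha$ modulo $\mathbb Z^R$.

For a lattice $\Lambda$ and a subspace $W$ spanned by lattice vectors, let $d_\Lambda(W)$ be the covolume of $W\cap\Lambda$ in $W$, with $d_\Lambda(0)=1$. We use two standard facts (see [7, §§3, 5]):
$$\#(\Lambda\cap[-1,1]^{2n})\ll\max_Wd_\Lambda(W)^{-1},\qquad d_\Lambda(W\cap W')\,d_\Lambda(W+W')\le d_\Lambda(W)\,d_\Lambda(W').\tag{6}$$
Fix a large prime $q$, put $K=q^{n+1}$, and define
$$\varphi_\Lambda(W)=\frac{K^{(\dim W)^2}}{d_\Lambda(W)},\qquad\varphi(\Lambda)=\max_W\varphi_\Lambda(W),\qquad h(X,\alpha)=X^{-n}\varphi(\Lambda(X,\alpha)).$$
By (3) and (6), $|S(\alpha)|^2\ll P^\varepsilon h(P,\alpha)$.

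**Lemma 7.** *There is a constant $c_0\ge1$, independent of $q$, $X$ and $\alpha$, such that*
$$\sum_{\beta\bmod q}h(X,\alpha+\beta/q)^{1/\kappa}\le c_0\,h(X/q,q^2\alpha)^{1/\kappa}.$$

*Proof.* Let $\Lambda^+=\{(x/X,X(T_\alpha x+y/q)):x,y\in\mathbb Z^n\}$ and $\Lambda^-=q\Lambda^+$. The coordinates $(x,y)$ identify $\Lambda^+/\Lambda^-$ with $\mathbb F_q^{2n}$. The lattices $\Lambda_\beta=\Lambda(X,\alpha+\beta/q)$ and $\Lambda_\infty=\Lambda(X/q,q^2\alpha)$ are the preimages of
$$G_\beta=\{y=T_\beta x\}\quad\text{and}\quad G_\infty=\{x=0\}.$$
If $H$ is the image of $W\cap\Lambda^+$ in $\mathbb F_q^{2n}$, then for $*=\beta$ or $\infty$,
$$\varphi_{\Lambda_*}(W)=q^{\dim(H\cap G_*)}\varphi_{\Lambda^-}(W).\tag{7}$$

Call $W$ *dominant* if $\varphi_{\Lambda^-}(W)\ge q^{-n}\varphi(\Lambda^-)$. By (7), each $\varphi(\Lambda_\beta)$ is attained at a dominant subspace. If $W\neq W'$ were dominant and of equal dimension, (6) would give
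$$\varphi_{\Lambda^-}(W\cap W')\,\varphi_{\Lambda^-}(W+W')\ge K^2q^{-2n}\varphi(\Lambda^-)^2>\varphi(\Lambda^-)^2,$$
which is impossible. So there are at most $2n+1$ dominant subspaces.

Fix one, and write $H=\{(x,y):B_1x+B_2y=0\}$. By (7),
$$X^{-n}\varphi_{\Lambda_\beta}(W)\le q^{-\rho(\beta)}h(X/q,q^2\alpha),\qquad\rho(\beta)=\operatorname{rank}(B_1+B_2T_\beta)+\dim\ker B_2 .$$
Over $\overline{\mathbb F}_q$, consider the cone
$$\{(\beta,t):\operatorname{rank}(tB_1+B_2T_\beta)+\dim\ker B_2\le r\}.$$
Its intersection with $t=0$ lies in $Z_r^{(q)}$, because $\operatorname{rank}T_\beta\le\operatorname{rank}(B_2T_\beta)+\dim\ker B_2$. So the cone has dimension at most $1+r/\kappa$, and its slice $t=1$ has dimension at most $r/\kappa$. Hence $\#\{\beta\in\mathbb F_q^R:\rho(\beta)\le r\}\ll q^{r/\kappa}$. As $0\le\rho\le2n$, we get $\sum_\beta q^{-\rho(\beta)/\kappa}\ll1$. Sum over the dominant $W$. ∎

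Put $H_m(\alpha)=h(Pq^{-m/2},q^m\alpha)^{1/\kappa}$ and $J_m=\int_{[0,1]^R}H_mH_{m+1}$. The function $H_{m+1}$ is periodic under $q^{-m-1}\mathbb Z^R$, so Lemma 7 gives
$$J_m=q^{-R}\int H_{m+1}(\alpha)\sum_{\beta\bmod q}H_m(\alpha+\beta q^{-m-1})\,d\alpha\le c_0q^{-R}J_{m+1}.$$
For $m=\lfloor2\log P/\log q\rfloor$ the lattices defining $J_m$ lie in a compact set depending only on $q$, so $J_m\ll_q1$. Also $\Lambda(P,\alpha)\subset q^{-1/2}\Lambda(Pq^{-1/2},q\alpha)$, so $H_0\ll_qH_1$. Therefore
$$\int|S|^{4/\kappa}\ll_qP^\varepsilon J_0\ll_qP^{-2R+\varepsilon+2\log c_0/\log q}.$$
Taking $q$ large in terms of $\varepsilon$ proves (1) for $k=2$.

## 4. Bias of multilinear forms

For $X\ge1$ let $\mu_X$ be the probability measure on $\mathbb Z^N$ proportional to $\exp(-\pi|x|^2/X^2)$. By Poisson summation,
$$\mu_X(x)\asymp_NX^{-N}\exp(-\pi|x|^2/X^2),\qquad\widehat{\mu}_X(\xi)\asymp_N\exp(-\pi X^2\|\xi\|^2).\tag{8}$$
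For a $k$-linear map $\theta:(\mathbb Z^N)^k\to\mathbb R/\mathbb Z$ define
$$b_X(\theta)=\mathbb E\,e(\theta(x_1,\dots,x_k)),$$
where the $x_i$ are independent with law $\mu_X$. This is multiplicative on direct sums. We abbreviate $b_X(\alpha\cdot T)$ to $b_X(\alpha)$.

**Lemma 8.** *We have $0\le b_X(\theta)\le1$. Moreover:*

*(a) Let $\theta'(x_1,\dots,x_k)=\theta(M_1x_1,\dots,M_kx_k)$, where the $M_i$ are integer matrices of operator norm at most $cX/Y$, and $c,Y\ge1$. Then $b_X(\theta)\ll b_Y(\theta')$, with a constant depending only on $c$, $k$ and the dimensions.*

*(b) Split each variable as $x_i=(u_i,v_i)$. If $\theta((u_1,0),x_2,\dots,x_k)$ does not depend on $v_2,\dots,v_k$, then $b_X(\theta)\le b_X(\theta|_{v=0})\,b_X(\theta|_{u=0})$.*

*(c) For a prime $q>k$ and $\beta\in\mathbb F_q^R$ we have $b_q(\beta/q)\ll q^{-\operatorname{rk}_q\beta}$.*

*(d) $|S(\alpha)|^{2^{k-1}}\ll P^\varepsilon b_P(\alpha)$.*

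*Proof.* Suppose the $x_i$ have any laws with nonnegative Fourier transforms. Averaging $e(\theta)$ over one variable gives a value of its Fourier transform, which is a nonnegative function of the others. Hence $\mathbb E\,e(\theta)\ge0$. For the same reason, if one law $\mu$ is replaced by another such law $\mu'$ with either $\mu\ll\mu'$ or $\widehat\mu\ll\widehat{\mu'}$ pointwise, then the old mean is $\ll$ the new one.

(a) By (8), $\mu_X\ll\mu_{cX}$ and $\widehat\mu_{cX}(\xi)\ll\widehat\mu_Y(M_i^t\xi)$. The last function is the Fourier transform of the image of $\mu_Y$ under $M_i$. Replace the laws one at a time.

(b) We have $\theta=\theta|_{v=0}(u_1,\dots,u_k)+\theta((0,v_1),x_2,\dots,x_k)$. Averaging the exponential of the first term over $u_1$ gives a nonnegative function of $u_2,\dots,u_k$ with mean $b_X(\theta|_{v=0})$.

For fixed $u_2,\dots,u_k$, the second term is a multi-affine function $\vartheta$ of $v_1,\dots,v_k$, with $k$-linear part $\theta|_{u=0}$. Averaging over $v_i$ first and taking absolute values shows that $|\mathbb E\,e(\vartheta)|$ does not decrease when the terms not involving $v_i$ are deleted. Doing this for each $i$ gives $|\mathbb E\,e(\vartheta)|\le b_X(\theta|_{u=0})$.

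(c) The reduction of $\mu_q$ modulo $q$ is $\ll$ the uniform measure. So $b_q(\beta/q)$ is $\ll$ the density in $\mathbb F_q^{(k-1)n}$ of the cone $\{\beta\cdot T(\cdot,x_2,\dots,x_k)=0\}$. This cone meets the diagonal in the singular locus of $\beta\cdot F$, so its codimension is at least $\operatorname{rk}_q\beta$.

(d) Averaging over $x_1$ and using (8) gives $b_P(\alpha)\gg P^{-(k-1)n}N(\alpha)$. Apply (3). ∎

## 5. Repulsion along a tree

Fix $L\ge1$ and let $\Omega=\{0,1\}^L$. For $0\le j\le L$, a *$j$-cluster* is a subset of $\Omega$ obtained by fixing $\omega_{j+1},\dots,\omega_L$. If $j\ge1$, a $j$-cluster $c$ splits into two $(j-1)$-clusters $c^0,c^1$ according to the value of $\omega_j$.

Put $m_j=\lceil2^{j-1}/(k-1)\rceil$. Let $\mathcal A$ be the set of triples $a=(j,c,l)$, where $1\le j\le L$, $c$ is a $j$-cluster and $1\le l\le m_j$. Call $j=j(a)$ the *level* of $a$. Each level has $2^{L-j}m_j\ge2^{L-1}/(k-1)$ elements.

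For $\mathbf a=(a_1,\dots,a_k)\in\mathcal A^k$ put
$$\ell(\mathbf a)=\begin{cases}j-1&\text{if all the }a_i\text{ have the same level }j,\\ \min_ij(a_i)&\text{otherwise.}\end{cases}$$

**Lemma 9.** *There are functions $\psi_a,\phi_a:\Omega\to\mathbb Q[z,z^{-1}]$, for $a\in\mathcal A$, with the following property. For every $\mathbf a\in\mathcal A^k$ and every $\ell(\mathbf a)$-cluster $\mathcal C$, the sum*
$$G_{\mathbf a,\mathcal C}=\sum_{\omega\in\mathcal C}\psi_{a_1}(\omega)\phi_{a_2}(\omega)\cdots\phi_{a_k}(\omega)$$
*lies in $\mathbb Q[z]$. Its constant term is $(-1)^\iota$ if $a_1=\dots=a_k=(j,c,l)$ and $\mathcal C=c^\iota$, and is $0$ otherwise.*

*Proof.* It suffices to find functions with values in $\mathbb Q(z)$ for which each $G_{\mathbf a,\mathcal C}$ is regular at $0$ with the stated value. Multiplying them by a suitable polynomial with constant term $1$ then removes all poles other than $z=0$.

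*Construction.* Put
$$h_j=(4^{L+1}k)^{L-j},\qquad\lambda_j=z^{2(k-1)h_j},\qquad w_j=z^{(k-1)(2^j-1)h_j},\qquad t_\omega=\sum_{i=1}^L\omega_i\lambda_i .$$
For $a=(j,c,l)$ let $t_c=\sum_{i>j}\omega_i\lambda_i$, where $\omega\in c$, and let $t_a=t_c+l\lambda_j$. Let $g_{j,l}$ be the rational polynomial of degree less than $m_j$ that equals $1$ at $l$ and $0$ at the other points of $\{1,\dots,m_j\}$. Define
$$\Phi_a(t)=z^{(2^j-1)h_j}\,g_{j,l}\big((t-t_c)/\lambda_j\big).$$
Since $2(k-1)(m_j-1)\le2^j-2$, we have
$$\Phi_a\in z^{h_j}\mathbb Q[z,t].\tag{9}$$
Let $\phi_a$ and $\psi_a$ vanish outside $c$. For $\omega\in c^\iota$ put
$$\phi_a(\omega)=\Phi_a(t_\omega),\qquad\psi_a(\omega)=\frac{(-1)^\iota}{w_j}\prod_{\omega'\in c^\iota\setminus\{\omega\}}\frac{t_a-t_{\omega'}}{t_\omega-t_{\omega'}}.$$

We claim that for every $\Pi\in\mathbb Q[z,t]$,
$$\sum_{\omega\in c^\iota}\psi_a(\omega)\Pi(t_\omega)\in(-1)^\iota w_j^{-1}\Pi(t_a)+z\mathbb Q[z].\tag{10}$$
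Divide $\Pi$ by the monic polynomial $D(t)=\prod_{\omega\in c^\iota}(t-t_\omega)$, obtaining $\Pi=\Pi_1D+\Pi_0$ in $\mathbb Q[z][t]$. By Lagrange interpolation, the sum in (10) equals $(-1)^\iota w_j^{-1}\Pi_0(t_a)$. Each of the $2^{j-1}$ factors of $D(t_a)$ is divisible by $\lambda_j$, so $D(t_a)$ is divisible by $zw_j$. This proves (10).

Now fix $\mathbf a$ and $\mathcal C$. Write $a_1=a=(j,c,l)$ and $\Pi=\Phi_{a_2}\cdots\Phi_{a_k}$. Since $\ell(\mathbf a)\le j(a_i)$, the set $\mathcal C$ is either contained in the cluster of $a_i$ or disjoint from it. If it is disjoint from one of them, then $G_{\mathbf a,\mathcal C}=0$. So assume it is contained in all of them. Then $G_{\mathbf a,\mathcal C}=\sum_{\omega\in\mathcal C}\psi_a(\omega)\Pi(t_\omega)$.

*Case 1: all levels equal $j$.* Then $a_i=(j,c,l_i)$ and $\mathcal C=c^\iota$ for some $\iota$. We have $\Pi(t_a)=w_j$ if every $l_i$ equals $l$, and $\Pi(t_a)=0$ otherwise. Apply (10).

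*Case 2: the least level is $j$, but the levels are not all equal.* Then $\mathcal C=c^0\cup c^1$, and the two main terms in (10) cancel.

*Case 3: the least level is $\ell<j$.* Then $\mathcal C$ is an $\ell$-cluster inside some $c^\iota$, and $z^{h_\ell}$ divides $\Pi$ by (9). Let
$$\varrho=\prod_{\omega\in\mathcal C,\ \omega'\in\Omega\setminus\mathcal C}(t_\omega-t_{\omega'}).$$
This is the resultant of $\prod_{\omega\in\mathcal C}(t-t_\omega)$ and $\prod_{\omega'\notin\mathcal C}(t-t_{\omega'})$, so it lies in the ideal they generate in $\mathbb Q[z,t]$. Hence some $U\in\mathbb Q[z,t]$ satisfies $U(t_\omega)=\varrho\,1_{\mathcal C}(\omega)$ for all $\omega\in\Omega$. Applying (10) to $z^{-h_\ell}U\Pi$ gives
$$G_{\mathbf a,\mathcal C}\in z^{h_\ell}(\varrho w_j)^{-1}\mathbb Q[z].$$
Each factor of $\varrho$ vanishes at $0$ to order at most $2kh_{\ell+1}$. So $\varrho w_j$ vanishes to order at most $(2k4^L+k2^L)h_{\ell+1}<h_\ell$. Thus $G_{\mathbf a,\mathcal C}$ vanishes at $0$. ∎

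**Proposition 10.** *Let $q$ be a prime, large in terms of $k$, $n$, $L$ and $\varepsilon$. Let $r_1,\dots,r_L\in[0,n]$, and let $\alpha_\omega\in(\mathbb R/\mathbb Z)^R$ for $\omega\in\Omega$. Suppose that whenever $j$ is the largest index with $\omega_j\ne\omega_j'$,*
$$q^{k(j-1)}(\alpha_\omega-\alpha_{\omega'})=\beta/q\quad\text{for some }\beta\in\mathbb F_q^R\text{ with }\operatorname{rk}_q\beta\ge r_j.\tag{11}$$
*Then*
$$\min_\omega b_{q^L}(\alpha_\omega)\ll_{L,\varepsilon}q^{\,\varepsilon-(r_1+\dots+r_L)/(2(k-1)^2)}.$$

*Proof.* Let $d_0\ge0$ bound the degrees of all the $G_{\mathbf a,\mathcal C}$. Take a large integer $M$ and put $Y=(k-1)M+d_0$. By interpolation there are rationals $\xi_v(y)$, for $0\le v<Y$, such that
$$\sum_{y=1}^Y\xi_v(y)G(y)=[z^v]G\qquad\text{whenever }\deg G<Y.$$
Here $[z^v]$ denotes the coefficient of $z^v$. For $a\in\mathcal A$, $0\le u<M$ and $1\le y\le Y$ define
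$$\psi_{a,u}(\omega,y)=\Delta\,\xi_{(k-1)u}(y)\,\psi_a(\omega)|_{z=y},\qquad\phi_{a,u}(\omega,y)=\Delta\,y^u\,\phi_a(\omega)|_{z=y},$$
where the positive integer $\Delta$ is chosen to make all these numbers integers. They depend only on $k$, $L$ and $M$, so we may assume $q\nmid\Delta$.

Consider the direct sum
$$\Theta=\sum_{\omega\in\Omega}\sum_{y=1}^Y\alpha_\omega\cdot T(x_{1,\omega,y},\dots,x_{k,\omega,y}).$$
Let $\Theta'$ be the form in new variables $X_{i,a,u}\in\mathbb Z^n$ obtained by substituting
$$x_{1,\omega,y}=\sum_{a,u}q^{j(a)-1}\psi_{a,u}(\omega,y)X_{1,a,u},\qquad x_{i,\omega,y}=\sum_{a,u}q^{j(a)-1}\phi_{a,u}(\omega,y)X_{i,a,u}\quad(i\ge2).$$
The matrices have norm $O(q^{L-1})$, so Lemma 8(a) gives
$$\prod_\omega b_{q^L}(\alpha_\omega)^Y=b_{q^L}(\Theta)\ll b_q(\Theta').\tag{12}$$

We now compute $\Theta'$. Put $|\mathbf a|=\sum_i(j(a_i)-1)$. If $\ell=\ell(\mathbf a)\ge1$, then $|\mathbf a|\ge k(\ell-1)+1$. By (11), $q^{|\mathbf a|}\alpha_\omega$ is therefore constant on each $\ell$-cluster $\mathcal C$. This is trivially true when $\ell=0$. Denote the constant value by $\alpha_{\mathbf a,\mathcal C}$. The coefficient of $T(X_{1,a_1,u_1},\dots,X_{k,a_k,u_k})$ in $\Theta'$ is then
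$$\sum_{\mathcal C}\Big(\Delta^k\,[z^{(k-1)u_1-u_2-\dots-u_k}]\,G_{\mathbf a,\mathcal C}\Big)\,\alpha_{\mathbf a,\mathcal C},\tag{13}$$
and the bracketed numbers are integers.

Suppose $u_2,\dots,u_k\ge u_1$. Since $G_{\mathbf a,\mathcal C}$ is a polynomial, (13) vanishes unless all the $u_i$ are equal. If they are equal, Lemma 9 shows that (13) vanishes unless all the $a_i$ equal some $(j,c,l)$. In that case it is $\Delta^kq^{k(j-1)}(\alpha_\omega-\alpha_{\omega'})$ with $\omega\in c^0$ and $\omega'\in c^1$. By (11), this equals $\beta_c/q$ with $\operatorname{rk}_q\beta_c\ge r_j$.

We may thus apply Lemma 8(b) repeatedly, splitting off the variables with $u=0$, then those with $u=1$, and so on. Each of the $M$ resulting blocks is the direct sum of the forms $\beta_c\cdot T/q$ over $(j,c,l)\in\mathcal A$. By Lemma 8(c),
$$b_q(\Theta')\ll q^{-M2^{L-1}(r_1+\dots+r_L)/(k-1)}.$$
Insert this in (12) and take the $2^LY$-th root. Since $M/Y\to1/(k-1)$ and $\sum r_j\le nL$, the result follows on choosing $M$ large in terms of $k$, $n$, $L$ and $\varepsilon$. ∎

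## 6. Proof of (1) for $k\ge3$

Put $\lambda=2k(k-1)^2/\kappa$. For $0<\eta\le1$ let $E=\{\alpha\in(\mathbb R/\mathbb Z)^R:b_P(\alpha)\ge\eta\}$. We shall prove
$$\operatorname{meas}E\ll P^{-kR+\varepsilon}\eta^{-\lambda}.\tag{14}$$
Dyadic summation over $\eta\ge P^{-kR/\lambda}$ then gives $\int b_P^\lambda\ll P^{-kR+\varepsilon}$. By Lemma 8(d) this implies (1), because $2^{k-1}\lambda=C_k/\kappa$.

We may assume that $\operatorname{meas}E>0$ and that $P$ is large. Fix a large $L$, and choose a prime $q$ with $\frac12P^{1/(L+1)}\le q\le P^{1/(L+1)}$. Let $\Gamma_m=(q^{-m}\mathbb Z/\mathbb Z)^R$. Some coset of $\Gamma_{kL}$ meets $E$ in a set $E_0$ with $|E_0|\ge q^{kLR}\operatorname{meas}E$.

*Making the branching uniform.* For $m=0,1,\dots,kL-1$ in turn, do the following. For each $\Gamma_{m+1}$-coset meeting $E_m$, count the $\Gamma_m$-cosets inside it that meet $E_m$. Sort the $\Gamma_{m+1}$-cosets into $O(\log q)$ classes by the dyadic size of this count. Let $E_{m+1}$ be the part of $E_m$ in the class that holds the most points.

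Only whole $\Gamma_{m+1}$-cosets are discarded at stage $m$, so the counts from earlier stages are unaffected in the surviving cosets. The final set $E'$ therefore has the following property, for certain integers $1\le B_m\le q^R$. Each $\Gamma_{m+1}$-coset meeting $E'$ contains between $B_m$ and $2B_m$ cosets of $\Gamma_m$ that meet $E'$. In particular,
$$q^{kLR}\operatorname{meas}E\ll q^\varepsilon|E'|\ll q^\varepsilon\prod_{m<kL}B_m.\tag{15}$$

*Finding a tree.* Let $\rho_m\in[0,n]$ be the least integer $r$ with $\#Z_r^{(q)}(\mathbb F_q)\ge B_m$. By (2), $B_m\ll q^{\rho_m/\kappa}$. Given $\alpha\in E'$, at least $B_m$ vectors $\beta\in\mathbb F_q^R$ satisfy $q^m(\alpha'-\alpha)=\beta/q$ for some $\alpha'\in E'$. By the minimality of $\rho_m$, one of them has $\operatorname{rk}_q\beta\ge\rho_m$. Call a corresponding $\alpha'$ an *$m$-partner* of $\alpha$.

Choose $0\le i<k$ so that the numbers $r_j=\rho_{k(j-1)+i}$ satisfy $\sum_{j=1}^Lr_j\ge\frac1k\sum_m\rho_m$. Pick any $\alpha_{(0,\dots,0)}\in E'$. For $j=L,L-1,\dots,1$ in turn, take each $\omega$ with $\omega_1=\dots=\omega_j=0$, and let $\omega'$ be $\omega$ with its $j$-th entry changed to $1$. Define $\alpha_{\omega'}$ to be a $(k(j-1)+i)$-partner of $\alpha_\omega$.

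The steps after step $j$ move points only by elements of $\Gamma_{k(j-1)+i}$. Hence the points $q^i\alpha_\omega$ satisfy (11). Multiplying $i$ of the $k$ variables by $q$ in Lemma 8(a) gives $b_P(\alpha)\ll b_{q^L}(q^i\alpha)$. So Proposition 10 yields
$$\eta\ll q^{\,\varepsilon-\sum_m\rho_m/(2k(k-1)^2)}.$$
It follows that $\prod B_m\ll q^{\sum\rho_m/\kappa}\ll q^{\lambda\varepsilon}\eta^{-\lambda}$. Since $q^{kLR}\gg P^{kR-kR/(L+1)}$, (15) gives (14) on taking $L$ large. Theorem 1 is proved. ∎

## 7. Semisimple algebras

The algebra $A\otimes\mathbb C$ is a product of matrix algebras. By Lemma 5(b), it suffices to bound $\kappa$ from below on each $M_d(\mathbb C)$. There we write linear functionals as $x\mapsto\operatorname{tr}(\beta x)$. Multiplying a map by $a_i\in A^\times$ does not change $\kappa$. To show $\kappa\ge\kappa_0$, it suffices to partition $M_d(\mathbb C)$ into finitely many constructible sets $\Sigma$ on each of which the rank is at least $\kappa_0\dim\Sigma$.

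### Proof of Theorem 3

(a) Let $\rho(\beta)$ be the rank of $\operatorname{tr}(\beta x^2)$, which is the rank of $x\mapsto\beta x+x\beta$. Let $o(\beta)$ be the dimension of the conjugacy class of $\beta$. If $n_i(\lambda)$ counts the Jordan blocks of size at least $i$ with eigenvalue $\lambda$, the standard formula for spaces of intertwiners gives
$$d^2-\rho=\sum_{\lambda,i}n_i(\lambda)n_i(-\lambda),\qquad d^2-o=\sum_{\lambda,i}n_i(\lambda)^2 .$$
Let $u$ be the number of pairs $\{\lambda,-\lambda\}$, with $\lambda\ne0$, that meet the spectrum. Let $v$ be the number of these for which $\lambda$ and $-\lambda$ have the same Jordan type. Then
$$\rho-o=\sum_{\{\pm\lambda\}}\sum_i\big(n_i(\lambda)-n_i(-\lambda)\big)^2\ge u-v .$$
Partition the matrices by their Jordan types at $0$ and at these pairs. The part containing $\beta$ has dimension at most $o+u\le\rho+v$.

Suppose $v\ge1$. Then $\beta$ has $t\ge2v$ distinct eigenvalues, and $t=3$ if $d=3$. If their multiplicities are $m_\lambda$, then
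$$\rho\ge o\ge\sum_\lambda m_\lambda(d-m_\lambda)\ge t(d-1).$$
So $v\le\rho/2$ if $d=2$, and $v\le\rho/6$ if $d\ge3$. Consequently
$$\kappa(x^2)\ge1\quad(d=1),\qquad\kappa(x^2)\ge\tfrac23\quad(d=2),\qquad\kappa(x^2)\ge\tfrac67\quad(d\ge3).$$
Since $7\cdot\frac23>4$ and $5\cdot\frac67>4$, Lemma 5(a) and Theorem 1 apply.

(b) A box of volume zero has $\mathfrak J=0$. So a Hardy–Littlewood quadratic system has $O(P^{n-2R-\delta})$ zeros of height at most $P$ on any proper rational subspace. But $x_1^2+x_2^2-x_3^2-x_4^2$ has $\gg P^{2R}=P^{n-2R}$ zeros with $x_1=x_3$ and $x_2=x_4$.

Now let $A$ be a quaternion algebra over a field of degree $m$. As observed in [1], elements of reduced trace zero have central squares. So the $\gg P^{9m}$ trace-zero triples of height at most $P$ give only $O(P^{2m})$ values of $x_1^2+x_2^2+x_3^2$. By Cauchy–Schwarz, $x_1^2+x_2^2+x_3^2-x_4^2-x_5^2-x_6^2$ has $\gg P^{16m}=P^{n-2R}$ zeros in the trace-zero subspace.

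(c) If $\beta$ has rank $t$, then $\operatorname{tr}(\beta xy)$ has rank $2dt$. Such $\beta$ form a set of dimension $t(2d-t)$. Thus $\kappa(xy)=2d/(2d-1)>1$, and four summands suffice. ∎

### Proof of Theorem 4

Put $r=\operatorname{rk}f^{\rm ab}$ and $r'=r/(k-1)^2$. We show that $\kappa(f)\ge r'/24$ on every $M_d(\mathbb C)$. Theorem 1 then gives the first assertion. The second follows from the case $f=X^k$, $r=1$, together with Lemma 5(a).

Let $\rho(\beta)$ be the rank of the form $\operatorname{tr}(\beta f(X))$ on $M_d(\mathbb C)^s$. It is subadditive, lower semicontinuous, and invariant under conjugation and nonzero scaling.

*Step 1: $\rho(I_d)\ge r'd^2$.* We use a quadratic weight, in the spirit of Strassen [16]. The singular locus of $\operatorname{tr}f$ is defined by $f_1(X)=\dots=f_s(X)=0$. Here the cyclic derivatives $f_i$ are noncommutative forms of degree $k-1$, and $f_i^{\rm ab}=\partial_if^{\rm ab}$. Let $x_{ab}\in\mathbb C^s$ be the vector of $(a,b)$ entries of $X$. Then
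$$f_i(X)_{ab}=\sum_{a=a_0,a_1,\dots,a_{k-1}=b}\tilde f_i(x_{a_0a_1},\dots,x_{a_{k-2}a_{k-1}}),$$
where $\tilde f_i$ is multilinear and $\tilde f_i(x,\dots,x)=\partial_if^{\rm ab}(x)$.

Keep the equations with $b=a+(k-1)l$ for some $l\in\mathbb Z$. Replace each $x_{uv}$ by $z^{(u-v)^2}x_{uv}$, divide by $z^{(k-1)l^2}$, and let $z\to0$. By strict convexity only the arithmetic progression from $a$ to $b$ survives, leaving
$$\tilde f_i(x_{a,a+l},\dots,x_{b-l,b})=0\qquad(1\le i\le s).\tag{16}$$
By semicontinuity, $\rho(I_d)$ is at least the codimension of this limiting system. For a single progression, (16) has codimension at least $r$, as one sees on the diagonal. Progressions with no common step $(u,u+l)$ involve disjoint variables.

For $0<|l|<d$, the $d-|l|$ steps $(u,u+l)$ form at most $|l|$ paths. Cutting them into progressions wastes at most $k-2$ steps per path, and so gives at least $d/(k-1)-|l|$ progressions. For $l=0$ there are $d$. Since $\sum_{l\in\mathbb Z}\max(y-|l|,0)\ge y^2$ for $y\ge0$, we obtain at least $d^2/(k-1)^2$ progressions with no common steps. This proves Step 1.

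The nonzero scalar matrices form a set of dimension $1$ on which $\rho\ge r'$. This also settles $d=1$. Now let $d\ge2$ and $m=\lfloor d/2\rfloor$. For $1\le t\le m$ let $N_t$ be a matrix of rank $t$ and square zero; all such matrices are conjugate.

*Step 2: $\rho(N_t)\ge r'mt/2$.* Let $J=\operatorname{diag}(I_m,-I_m)$, padded with a zero if $d$ is odd. Restricting to block-diagonal $X$ and using Step 1 gives $\rho(J)\ge2r'm^2$. The matrix $J$ is conjugate to $\left(\begin{smallmatrix}0&I_m\\I_m&0\end{smallmatrix}\right)$, padded likewise, which is a sum of two conjugates of $N_m$. So $\rho(N_m)\ge r'm^2$.

Also $N_m$ is a sum of $\lceil m/t\rceil\le2m/t$ square-zero matrices of rank at most $t$. Each of these is a limit of conjugates of $N_t$. Step 2 follows.

*Step 3: nonscalar $\beta$.* Let $p=\min_\lambda\operatorname{rank}(\beta-\lambda I_d)\ge1$. The rational canonical form splits $\mathbb C^d$ into cyclic subspaces of dimensions $d_i$, with $\sum(d_i-1)=p$. In each, take a basis $w,\beta w,\dots,\beta^{d_i-1}w$ and select the first $\lfloor d_i/2\rfloor$ of the vectors $w,\beta^2w,\beta^4w,\dots$. Let $U$ be the span of all selected vectors, and $U'$ the span of the remaining basis vectors.

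Then $t=\dim U\ge p/2$, and $\beta$ maps $U$ injectively into $U'$. Let $g_z$ act by $z$ on $U$ and by $1$ on $U'$. As $z\to0$, the matrix $zg_z\beta g_z^{-1}$ tends to a conjugate of $N_t$. Hence $\rho(\beta)\ge r'mp/4$.

The matrices with a given $p$ form a set of dimension at most $1+p(2d-p)\le2dp\le6mp$. Therefore $\kappa(f)\ge r'/24$. ∎

## 8. Proof of Theorem 2

Part (a), and part (b) for $k=2$, follow from Lemma 5 and Theorem 1. For $k\ge3$ the same argument gives (b) when $n-\sigma>C_kR$. The better constant is available because here *every* nonzero $\beta$ has rank at least $r=n-\sigma-R+1>k2^kR$, by Lemma 5(c). Comparing two points then suffices.

We use Rydin Myerson's two-point Weyl inequality [12, §3]. For $1<B\le P$,
$$\min(|S(\alpha)|,|S(\alpha+\gamma)|)^{2^k}\ll P^\varepsilon B^{-(k-1)n}U,$$
where $U$ counts the integer vectors $x_2,\dots,x_k\in[-B,B]^n$ for which every coefficient of $\gamma\cdot T(\cdot,x_2,\dots,x_k)$ is at distance less than $B^{k-1}P^{-k}$ from an integer.

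Choose a prime $q$ with $\frac12P^kB^{1-k}\le q\le P^kB^{1-k}$, so that $q\ge P/2$. Let $\gamma=\beta/q$ with $\beta\not\equiv0\pmod q$. For large $P$ we have $\operatorname{rk}_q\beta\ge r$, since the cone $Z^{(q)}_{r-1}$ has dimension $0$. The condition defining $U$ forces $\beta\cdot T(\cdot,x_2,\dots,x_k)\equiv0\pmod q$. As in Lemma 8(c), this variety has codimension at least $r$. Since $B\le2q$, we get $U\ll B^{(k-1)n-r}$.

So, for a large constant $c$, the set where $|S|^{2^k}>cP^\varepsilon B^{-r}$ meets each coset of $(q^{-1}\mathbb Z/\mathbb Z)^R$ at most once. Its measure is at most $q^{-R}\ll P^{-kR}B^{(k-1)R}$. Sum dyadically over $B\le P$, and bound the measure of the remaining set $\{|S|^{2^k}\le cP^{\varepsilon-r}\}$ by $1$. This gives
$$\int|S|^{k2^kR/r}\ll P^{-kR+\varepsilon}.$$
The exponent is less than $1$, so Lemma 6 applies. ∎
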